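\documentclass[12pt]{amsart}
\usepackage{amssymb,fullpage,enumerate}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bone}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\uL}{\underline{\Lambda}}
\newcommand{\uG}{\underline{G}}
\newcommand{\ut}{\underline{\tau}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The supercooled Stefan problem with blow-ups]{The supercooled Stefan problem with blow-ups: short proofs of regularity and uniqueness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Delarue, Nadtochiy and Shkolnikov described the regularity of the physical solutions to the one-dimensional supercooled Stefan problem and deduced their uniqueness, for bounded initial densities that are piecewise monotone on compacts. We give short, self-contained proofs of both theorems. Uniqueness follows from optional stopping and one integration by parts. It requires no regularity of the free boundary and holds for every initial distribution on the positive half-line. Regularity follows from Brownian scaling and a martingale run backward in time.
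\end{abstract}

\maketitle

\section{Introduction}

The freezing of a liquid that has been cooled below its freezing point is modeled, in one space dimension, by the supercooled Stefan problem
\begin{equation}\label{stefan}
\partial_t u=\frac12\partial_{xx}u\ \text{ for }x>\Lambda_t,\qquad
u(t,\Lambda_t)=0,\qquad
\dot\Lambda_t=\frac\alpha2\partial_xu(t,\Lambda_t),\qquad u(0,\cdot)=f.
\end{equation}
Here $-u\le0$ is the temperature, $\Lambda$ is the edge of the ice, and $\alpha>0$. It has been known since the work of \textsc{Sherman} \cite{She} that $\dot\Lambda$ can blow up in finite time. To go beyond the blow-ups, \textsc{Delarue}, \textsc{Nadtochiy} and \textsc{Shkolnikov} \cite{DNS} work with a probabilistic version of \eqref{stefan}. Given a random variable $X_{0-}>0$ and an independent standard Brownian motion $B$, a \textit{solution} is a pair $(X,\Lambda)$ such that
\begin{equation}\label{prob}
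X_t=X_{0-}+B_t-\Lambda_t,\qquad \Lambda_t=\alpha\PP(\tau\le t),\qquad \tau=\inf\{t\ge0:\,X_t\le0\}.
\end{equation}
With the convention $\Lambda_{0-}=0$, the solution is called \textit{physical} if
\begin{equation}\label{phys}
\Lambda_t-\Lambda_{t-}=\inf\Big\{x>0:\;\PP\big(\tau\ge t,\,X_{t-}\in(0,x]\big)<\frac x\alpha\Big\},\quad t\ge0.
\end{equation}
Physical solutions exist whenever $\EE[X_{0-}]<\infty$, see \cite[Theorem 6.5]{CRS}.

\medskip

The purpose of this paper is to give simpler proofs of the two main theorems of \cite{DNS}. We write $\rho(t,\cdot)$ and $p(t,\cdot)$ for the densities on $(0,\infty)$ of $X_{t-}\bone_{\{\tau\ge t\}}$ and $X_t\bone_{\{\tau\ge t\}}$. A function on $[0,\infty)$ \textit{changes monotonicity finitely often on compacts} if each $[0,R]$ is a finite union of intervals on which it is monotone. The first result is \cite[Theorem 1.1]{DNS}.

\begin{theorem}\label{thm:reg}
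Suppose that $X_{0-}$ has a bounded density $f$ which changes monotonicity finitely often on compacts, and let $(X,\Lambda)$ be a physical solution. For each $t>0$, the function $\rho(t,\cdot)$ is bounded, is real analytic on $(0,\infty)$, and changes monotonicity finitely often on compacts of $[0,\infty)$. For each $t\ge0$, exactly one of the following cases occurs, and its conclusion holds for some $\epsilon>0$.
\begin{enumerate}[(i)]
\item $\limsup_{x\downarrow0}x^{-1}\rho(t,x)<\infty$. Then $\Lambda$ is Lipschitz on $[t,t+\epsilon)$. It belongs to $C^1([t,t+\epsilon))$ if $t>0$, and also if $t=0$ and $\lim_{x\downarrow0}x^{-1}f(x)$ exists.
\item $\limsup_{x\downarrow0}x^{-1}\rho(t,x)=\infty$ and $\rho(t,0+)<1/\alpha$. Then $\Lambda$ is $1/2$-H\"older continuous on $[t,t+\epsilon)$.
\item $\rho(t,0+)\ge1/\alpha$. Then $\Lambda$ has at $t$ the (possibly zero) jump given by \eqref{phys}.
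\end{enumerate}
Whichever case occurs, $\Lambda\in C^1((t,t+\epsilon))$, and on $(t,t+\epsilon)\times(0,\infty)$ the function $p$ is real analytic in $x$ and solves, in the classical sense,
\begin{equation}\label{dir}
\partial_sp=\frac12\partial_{xx}p+\dot\Lambda_s\,\partial_xp,\qquad p(s,0)=0,\qquad\dot\Lambda_s=\frac\alpha2\partial_xp(s,0).
\end{equation}
\end{theorem}

\begin{remark}
The preprint version of \cite{DNS}, whose wording and numbering we follow, asserts the $C^1$-property in (i) at $t=0$ without assuming that $x^{-1}f(x)$ converges. This is the only assertion that we have changed. It is false as worded, and Remark \ref{rmk:counter} gives a counterexample.
\end{remark}

The second result is \cite[Theorem 1.4]{DNS}, where it is proved under the hypotheses of Theorem \ref{thm:reg}. Our argument uses none of them.

\begin{theorem}\label{thm:uniq}
For every random variable $X_{0-}>0$, the problem \eqref{prob} has at most one physical solution.
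\end{theorem}

In \cite{DNS}, uniqueness comes from a contraction estimate, and Theorem \ref{thm:reg} is needed to restart that estimate at an arbitrary time. Other contraction arguments are due to \textsc{Ledger} and \textsc{S{\o}jmark} \cite{LS1} and to \textsc{Mustapha} and \textsc{Shkolnikov} \cite{MS}. \textsc{Munoz} \cite{Mun} developed a regularity theory for general densities, much finer than Theorem \ref{thm:reg} at positive times, and combined it with \cite{DNS} to show that short time uniqueness implies global uniqueness.

The shortest earlier route that we know, and the closest to ours, is that of \textsc{Blore} and \textsc{Hambly} \cite[Theorem 3.1]{BH} (see also \cite[Section 8]{BFH}). They compare a physical solution with the minimal solution of \cite{CRS} through a Laplace transform identity. The jumps of the former enter with a favorable sign and those of the latter with an unfavorable one. They therefore use the physicality of the minimal solution and the regularity of its density to find an interval free of jumps after each time. The case in which jumps accumulate at time $0$ is left open there.

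We keep the comparison with the minimal solution and the observation about the favorable sign. In place of the Laplace transform we use the first moment, which served in \cite[Theorem 1.1]{HLS} to exhibit blow-ups. The new point is Lemma \ref{lem:key}: the total contribution of the jumps of the smaller solution never exceeds that of the larger one. As a result, jumps need not be excluded, there is no restarting in time, and we need not know that the minimal solution is physical. To the best of our knowledge, Theorem \ref{thm:uniq} is new in this generality.

\medskip

The proof of Theorem \ref{thm:reg} in \cite{DNS} uses Krylov-Safonov estimates, local well-posedness results from earlier papers, and a detailed study of the zero set of $\partial_xu$. We replace the first two by Proposition \ref{prop:scale}, which applies the running maximum estimate of \cite{LS1}, \cite[Section 5]{DNS} to $\Lambda$ and a time dilation of $\Lambda$. We replace the third by Proposition \ref{prop:mono}, which follows the values of $u$ backward in time. This is a martingale form of the lap number argument of \textsc{Matano} \cite{Mat}; a probabilistic treatment of sign changes through the continuity of paths appears in \cite{EW}. The step from Lipschitz to $C^1$ is the classical jump relation for heat potentials (cf.~\cite[Chapter 8]{Fri}), whose proof we include. The proofs of both theorems rely only on textbook facts from real analysis and about Brownian motion.

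\medskip

The paper is organized as follows. Section \ref{se:2} collects the properties of a solution away from the free boundary. Section \ref{se:3} contains the estimates on $\Lambda$, and Section \ref{se:4} completes the proof of Theorem \ref{thm:reg}. Theorem \ref{thm:uniq} is proved in Section \ref{se:5}, which can be read directly after Lemma \ref{lem:G}.

\section{Interior regularity}\label{se:2}

Let $(X,\Lambda)$ be any solution of \eqref{prob}. We put $Y_t:=X_{0-}+B_t$ and denote by $g_t$ the centered Gaussian density of variance $t$. Since $X$ is right-continuous and only jumps downward,
\begin{equation}\label{hit}
\Lambda_{\tau-}\le Y_\tau\le\Lambda_\tau\quad\text{on }\{\tau<\infty\}.
\end{equation}

\subsection{The distribution of the stopped process}
We encode the solution in the function
\[
G(t,x):=\alpha\PP(Y_{t\wedge\tau}\le x)-x,\quad t\ge0,\ x\in\RR.
\]

\begin{lemma}\label{lem:G}
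The following statements hold.
\begin{enumerate}[(a)]
\item $G$ is upper semicontinuous, and $\int_\RR|G(t,x)-G(s,x)|\dd x\le\alpha|t-s|^{1/2}$.
\item $G(t,x)=G(s,x)$ whenever $s\le t$ and $x<\Lambda_s$.
\item $G(t,\Lambda_t)=0$, and $G(t,x)=\alpha-x-\alpha\PP(Y_t>x,\,\tau\ge t)$ for $x\ge\Lambda_{t-}$.
\item For each $T>0$, $G$ is $C^\infty$ and satisfies $\partial_tG=\frac12\partial_{xx}G$ on $(0,T]\times(\Lambda_{T-},\infty)$.
\item If the solution is physical, then $G(t,\cdot)\ge0$ on $[0,\Lambda_t]$, and $G(t,\cdot)$ takes negative values in every right neighborhood of $\Lambda_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
The semicontinuity follows from the continuity of $Y$ and Fatou's lemma, and the integral in (a) is at most $\alpha\EE|B_{t\wedge\tau}-B_{s\wedge\tau}|$. For (b), note that $Y_{t\wedge\tau}$ and $Y_{s\wedge\tau}$ agree on $\{\tau\le s\}$ and, by \eqref{hit}, are both at least $\Lambda_s$ on $\{\tau>s\}$. Again by \eqref{hit}, we have $\{Y_{t\wedge\tau}\le\Lambda_t\}=\{\tau\le t\}$, and $Y_{t\wedge\tau}\le\Lambda_{t-}$ on $\{\tau<t\}$. This gives (c).

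For (d), let $\Psi(r,z):=\PP(B_r>z)$ if $r>0$ and $\Psi(r,z):=0$ if $r\le0$. This is a smooth solution of the heat equation on $\RR\times(0,\infty)$, and each of its derivatives is bounded on $\RR\times[\delta,\infty)$, for any $\delta>0$. For $t\in(0,T]$ and $x>\Lambda_{T-}$, the strong Markov property gives
\[
\PP(Y_t>x,\,\tau\ge t)=\PP(Y_t>x)-\EE\big[\Psi(t-\tau,x-Y_\tau)\,\bone_{\{\tau<T\}}\big].
\]
As $Y_\tau\le\Lambda_{T-}$ on $\{\tau<T\}$, we may differentiate under the expectation, and (d) follows from (c).

For (e), observe that $\alpha-\Lambda_{t-}=\alpha\PP(\tau\ge t)$ and that $X_{t-}>0$ almost surely on $\{\tau\ge t\}$. Hence, by (c),
\[
G(t,\Lambda_{t-}+x)=\alpha\PP\big(\tau\ge t,\,X_{t-}\in(0,x]\big)-x,\quad x\ge0,
\]
so that \eqref{phys} reads $\Lambda_t=\inf\{x>\Lambda_{t-}:\,G(t,x)<0\}$. Since $G(t,\Lambda_t)=0$, the second claim follows. Any $x\in[0,\Lambda_t]$ lies in $[\Lambda_{s-},\Lambda_s]$ for some $s\le t$. If $x<\Lambda_s$, then $G(t,x)=G(s,x)\ge0$ by (b) and \eqref{phys}. If $x=\Lambda_s$, then $G(t,x)\ge\alpha\PP(\tau\le s)-\Lambda_s=0$ by \eqref{hit}.
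\end{proof}

\subsection{The density}
From here to the end of Section \ref{se:4}, $X_{0-}$ has a bounded density $f$. We extend $f$ and $p(t,\cdot)$ by zero to $(-\infty,0]$. For $t\ge0$, define
\begin{equation}\label{back}
u(t,x):=\EE\big[f(x+B_t)\,\bone_{\{x+B_r>\Lambda_{t-r}\text{ for all }r\in(0,t]\}}\big],\quad x>\Lambda_{t-},
\end{equation}
and $u(t,x):=0$ for $x\le\Lambda_{t-}$. Brownian motion is reversible with respect to the Lebesgue measure, and $\{\tau\ge t\}=\{Y_s>\Lambda_s\text{ for all }s<t\}$. Therefore, $u(t,\cdot)$ is a density of $\PP(Y_t\in\mathrm{d}x,\,\tau\ge t)$. We work with the versions
\[
\rho(t,x)=u(t,\Lambda_{t-}+x),\qquad p(t,x)=u(t,\Lambda_t+x),\qquad x>0,
\]
which are bounded by $\|f\|_\infty$.

\begin{lemma}\label{lem:u}
For $t>0$, the function $\rho(t,\cdot)$ is real analytic on $(0,\infty)$, and $\lim_{x\downarrow0}x^{-1}\rho(t,x)$ exists in $[0,\infty]$. Moreover, $u$ is a smooth solution of the heat equation on $(0,t]\times(\Lambda_{t-},\infty)$.
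\end{lemma}

\begin{proof}
Put $b:=\Lambda_{t-}$. The constraint in \eqref{back} is satisfied until the path first hits $b$. For a path started from $b+x$, this hitting time has the density $r\mapsto xg_r(x)/r$. By the strong Markov property and the reflection principle,
\[
\rho(t,x)=\int_0^\infty\big(g_t(x-y)-g_t(x+y)\big)f(b+y)\dd y+x\int_0^t\frac{g_r(x)}r\,w(r)\dd r,
\]
where $w:(0,t)\to[0,\|f\|_\infty]$ does not depend on $x$. The first term is entire in $x$ and vanishes at $0$. The last integral is holomorphic on $\{\mathrm{Re}(x^2)>0\}$ and non-increasing in $x>0$. This proves the first two claims. In particular, $u(t,\cdot)$ is continuous on $(b,\infty)$, so $\alpha u=1+\partial_xG$ there by Lemma \ref{lem:G}(c). The last claim now follows from Lemma \ref{lem:G}(d).
\end{proof}

\section{Regularity of the free boundary}\label{se:3}

In this section, we fix $t\ge0$ and use the notation
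\[
L_s:=\Lambda_{t+s}-\Lambda_t,\qquad m(x):=\alpha\sup_{y\le x}p(t,y),\qquad S_h:=\max_{r\le h}B_r,\qquad K:=\alpha\|f\|_\infty.
\]
The quantity
\[
\beta(t,h):=\EE[m(L_h+S_h)]
\]
is non-decreasing in $h$ and tends to $\alpha\limsup_{x\downarrow0}p(t,x)$ as $h\downarrow0$.

\subsection{H\"older and Lipschitz continuity}

\begin{proposition}\label{prop:scale}
If $\beta(t,T)<1$, then
\begin{equation}\label{sqrt}
L_h-L_s\le\frac K{1-\beta(t,T)}\big(\sqrt h-\sqrt s\big),\quad 0\le s\le h\le T.
\end{equation}
If, in addition, $x^{-1}p(t,x)$ is bounded, then $L$ is Lipschitz on $[0,T]$.
\end{proposition}

\begin{proof}
Let $F(x):=\alpha\int_0^xp(t,y)\dd y$. Fix $h\in(0,T]$ and $\lambda\in[0,1]$, and put $\omega:=\sup_{s\le h}(L_s-L_{\lambda^2s})$. The Markov property at time $t$ and the symmetry of $B$ give the first of the identities
\[
L_s=\EE\Big[F\Big(\max_{r\le s}(L_r+B_r)\Big)\Big],\qquad
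L_{\lambda^2s}=\EE\Big[F\Big(\max_{r\le s}(L_{\lambda^2r}+\lambda B_r)\Big)\Big],
\]
and the second follows from it by Brownian scaling. For $s\le h$, the first maximum is at most $L_h+S_h$, and it exceeds the second by at most $\omega+(1-\lambda)S_h$. Subtracting the identities and taking the supremum over $s\le h$, we get
\[
\omega\le\beta(t,T)\,\omega+(1-\lambda)\,\EE[S_h\,m(L_h+S_h)].
\]
Since $L_h-L_{\lambda^2h}\le\omega<\infty$, the choice $\lambda=\sqrt{s/h}$ yields
\begin{equation}\label{scale}
L_h-L_s\le\big(1-\sqrt{s/h}\big)\,\frac{\EE[S_h\,m(L_h+S_h)]}{1-\beta(t,T)},\quad 0\le s\le h.
\end{equation}
Now \eqref{sqrt} follows from $m\le K$ and $\EE[S_h^2]=h$. If $m(x)\le Cx$, the expectation in \eqref{scale} is at most $C(L_h\sqrt h+h)$, which is $O(h)$ by \eqref{sqrt}. It remains to note that $(1-\sqrt{s/h})\,h\le h-s$.
\end{proof}

The next proposition covers densities that approach the critical level $1/\alpha$ at the boundary.

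\begin{proposition}\label{prop:lip}
If $p(t,\cdot)\le1/\alpha$ on $(0,3\delta)$ for some $\delta>0$, then $\Lambda$ is locally Lipschitz on $(t,t+\epsilon)$ for some $\epsilon>0$.
\end{proposition}

\begin{proof}
Choose $\epsilon>0$ so small that $L_\epsilon\le\delta/3$ and
\[
\gamma(s):=1-\PP(B_s\le-\delta)+K\,\PP(B_s\ge2\delta)<1,\quad s\in(0,\epsilon).
\]
Disregarding the absorption after time $t$, we find
\[
\alpha p(t+s,x)\le\alpha\EE[p(t,x+L_s+B_s)]\le\gamma(s),\quad s\in(0,\epsilon),\ x\in(0,2\delta/3].
\]
Thus, for a given $s\in(0,\epsilon)$ and all small enough $h>0$,
\[
\beta(t+s-h,2h)\le\gamma(s-h)+K\,\PP(S_{2h}>\delta/3)<1.
\]
By \eqref{sqrt}, applied with the starting time $t+s-h$, the function $\Lambda$ is Lipschitz near $t+s$.
\end{proof}

\subsection{Continuous differentiability}

\begin{proposition}\label{prop:C1}
Let $\Lambda$ be locally Lipschitz on $(t,t+\epsilon)$. Then $\Lambda\in C^1((t,t+\epsilon))$, the functions $p$ and $\partial_xp$ extend continuously to $(t,t+\epsilon)\times[0,\infty)$, and \eqref{dir} holds. If $\Lambda$ is Lipschitz on $[t,t+\epsilon)$, then also
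\begin{equation}\label{start}
\dot\Lambda_{t+s}=\frac\alpha{\sqrt s}\,\EE\big[B_1\,p(t,L_s+\sqrt sB_1)\big]+O(\sqrt s)\quad\text{as }s\downarrow0.
\end{equation}
\end{proposition}

\begin{proof}
\textit{First Step.} The function $L$ is absolutely continuous, being monotone, continuous at $0$ and locally Lipschitz on $(0,\epsilon)$. Hence, $\tau-t$ has the density $\dot L/\alpha$ on $(0,\epsilon)$, and $X_\tau=0$ when $\tau\in(t,t+\epsilon)$. Consider, for $s\in(0,\epsilon)$ and $x\in\RR$,
\[
v(s,x):=\alpha\EE[p(t,x+L_s+B_s)]-\int_0^sg_{s-r}(x+L_s-L_r)\,\dot L_r\dd r.
\]
By the strong Markov property, the two terms are $\alpha$ times the densities of $X_{t+s}$ on $\{\tau>t\}$ and on $\{t<\tau\le t+s\}$. So $v(s,x)=\alpha p(t+s,x)$ for $x>0$, and $v(s,x)=0$ for $x<0$. For $x\ne0$, we have $\partial_xv=R+J$, where
\begin{align*}
R(s,x)&:=\frac\alpha{\sqrt s}\,\EE\big[B_1\,p(t,x+L_s+\sqrt sB_1)\big]+\int_0^s\frac{L_s-L_r}{s-r}\,g_{s-r}(x+L_s-L_r)\,\dot L_r\dd r,\\
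J(s,x)&:=\int_0^s\frac xq\,g_q(x+L_s-L_{s-q})\,\dot L_{s-q}\dd q.
\end{align*}
Let $s$ range over a compact subset of $(0,\epsilon)$. Then $(L_s-L_r)/(s-r)$ is bounded over $r\in[0,s)$, and the range $r>s-\eta$ contributes $O(\sqrt\eta)$ to the integrals in $v$ and $R$, uniformly in $(s,x)$. It follows that $v$ and $R$ are continuous on $(0,\epsilon)\times\RR$. In particular, $v(s,0)=0$.

\medskip

\textit{Second Step.} The same bound on the difference quotients gives
\[
g_q(x+L_s-L_{s-q})=g_q(x)\big(1+O(|x|+q)\big),\quad |x|\le1.
\]
Therefore, locally uniformly in $s$,
\[
J(s,x)=\operatorname{sgn}(x)\int_0^sx^{-2}k(q/x^2)\,\dot L_{s-q}\dd q+O(|x|),\qquad k(q):=\frac{g_q(1)}q.
\]
The function $k$ is a probability density bounded by a multiple of $(1+q)^{-3/2}$. Hence, $J(s,0\pm)=\pm\dot L_s$ at every Lebesgue point $s$ of $\dot L$. Since $R+J=0$ for $x<0$, we obtain
\begin{equation}\label{volterra}
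\dot L_s=R(s,0)
\end{equation}
almost everywhere. The right-hand side is continuous, so $L\in C^1((0,\epsilon))$ and \eqref{volterra} holds everywhere. In turn, $J(s,x)\to\dot L_s$ and $\partial_xv(s,x)\to2\dot L_s$ as $x\downarrow0$, locally uniformly in $s$. This gives the continuity of $\partial_xp$ and the last identity in \eqref{dir}. The differential equation in \eqref{dir} follows from Lemma \ref{lem:u} and the chain rule. Finally, if $\dot L$ is bounded, the integral in $R(s,0)$ is $O(\sqrt s)$, and \eqref{volterra} becomes \eqref{start}.
\end{proof}

\section{Proof of Theorem \ref{thm:reg}}\label{se:4}

\subsection{Changes of monotonicity}

\begin{proposition}\label{prop:mono}
If $f$ changes monotonicity finitely often on compacts of $[0,\infty)$, then so does $\rho(t,\cdot)$, for every $t>0$.
\end{proposition}

\begin{proof}
\textit{First Step.} For $x>\Lambda_{t-}$, let $\sigma:=\inf\{r\in(0,t]:\,x+B_r\le\Lambda_{t-r}\}$, with $\inf\emptyset=\infty$. Then $\sigma>0$, and a finite infimum is attained because $\Lambda$ is upper semicontinuous. By \eqref{back} and the Markov property,
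\[
M_r:=u(t-r,x+B_r)\,\bone_{\{r<\sigma\}},\quad r\in[0,t],
\]
is a bounded martingale with $M_0=u(t,x)$. It is right-continuous by Lemma \ref{lem:u}. For any $\eta>0$, each of the events
\begin{equation}\label{events}
\{M_r>M_0-\eta\text{ for all }r\in[0,t]\},\qquad\{M_r<M_0+\eta\text{ for all }r\in[0,t]\}
\end{equation}
has positive probability. Otherwise, stopping $M$ when the inequality first fails would change its mean by at least $\eta$.

\medskip

\textit{Second Step.} Suppose that the conclusion is false. Since $u(t,\cdot)$ is analytic on $(\Lambda_{t-},\infty)$, it then has consecutive strict local extrema $x_1>x_2>\cdots$ tending to $\Lambda_{t-}$. Starting from a maximum, the values $u_k:=u(t,x_k)$ satisfy $u_1>u_2<u_3>\cdots$. Choose $\eta_k>0$ with $\eta_k+\eta_{k+1}<|u_k-u_{k+1}|$ for all $k$. Apply the first step with $x=x_k$ and $\eta=\eta_k$, and select one continuous path $\zeta^k=x_k+B$, from the first event in \eqref{events} if $k$ is odd and from the second if $k$ is even.

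For odd $k$, we have $u_k-\eta_k>u_{k+1}\ge0$. Thus $M$ does not vanish along $\zeta^k$, and
\[
\zeta^k_r>\Lambda_{t-r},\qquad u(t-r,\zeta^k_r)>u_k-\eta_k,\qquad r\in(0,t].
\]
For even $k$, the path $\zeta^k$ meets neither $\zeta^{k-1}$ nor $\zeta^{k+1}$. Indeed, up to and including a first meeting time we would have $\zeta^k_r\ge\zeta^{k+1}_r>\Lambda_{t-r}$, and hence
\begin{equation}\label{order}
u(t-r,\zeta^k_r)<u_k+\eta_k<u_{k\pm1}-\eta_{k\pm1}<u(t-r,\zeta^{k\pm1}_r),
\end{equation}
which is absurd at the meeting time. So the paths remain strictly ordered, and \eqref{order} holds at $r=t$. We have found points $\zeta^1_t>\zeta^2_t>\cdots>0$ with $f(\zeta^1_t)>f(\zeta^2_t)<f(\zeta^3_t)>\cdots$. This contradicts the assumption on $f$ on $[0,\zeta^1_t]$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:reg}]
The properties of $\rho(t,\cdot)$ for $t>0$ are contained in \eqref{back}, Lemma \ref{lem:u} and Proposition \ref{prop:mono}. In particular, $\rho(t,0+)$ exists for every $t\ge0$, and exactly one of the three cases occurs.

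As a translate of $\rho(t,\cdot)$, the function $p(t,\cdot)$ is monotone in a right neighborhood of $0$. By Lemma \ref{lem:G}(c),(e), the quantity
\[
\alpha\int_0^xp(t,y)\dd y-x=G(t,\Lambda_t+x)
\]
is negative for some arbitrarily small $x>0$. Hence, $p(t,\cdot)<1/\alpha$ along a sequence decreasing to $0$ and, by monotonicity, in a right neighborhood of $0$. Propositions \ref{prop:lip} and \ref{prop:C1}, together with Lemma \ref{lem:u}, now give the final assertion of the theorem.

The conclusion in case (iii) is the definition \eqref{phys}. In cases (i) and (ii), we have $\rho(t,0+)<1/\alpha$, so \eqref{phys} gives $\Lambda_t=\Lambda_{t-}$ and $p(t,\cdot)=\rho(t,\cdot)$. Thus $\beta(t,T)<1$ for small $T$. Proposition \ref{prop:scale} yields the H\"older continuity in case (ii) and the Lipschitz continuity in case (i).

It remains to prove the $C^1$-property in case (i). The limit $a:=\lim_{x\downarrow0}x^{-1}p(t,x)<\infty$ exists, by Lemma \ref{lem:u} if $t>0$ and by assumption if $t=0$. Since $L_s=O(s)$ and $x^{-1}p(t,x)$ is bounded, dominated convergence in \eqref{start} gives $\dot\Lambda_{t+s}\to\alpha a\,\EE[B_1B_1^+]=\alpha a/2$ as $s\downarrow0$. Therefore, $\Lambda\in C^1([t,t+\epsilon))$.
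\end{proof}

\begin{remark}\label{rmk:counter}
The proviso at $t=0$ in case (i) cannot be dropped. Let $f$ be a compactly supported Lipschitz probability density that equals $x(2+\sin\log x)$ on $(0,1/2]$ and is piecewise linear on $[1/2,\infty)$. It is increasing on $(0,1/2]$, so Theorem \ref{thm:reg} applies to the physical solution provided by \cite[Theorem 6.5]{CRS}, and $t=0$ falls into case (i). By \eqref{start} and $L_s=O(s)$,
\[
\dot\Lambda_s=\alpha\,\EE\big[B_1^2\big(2+\sin\log(\sqrt sB_1)\big)\bone_{\{B_1>0\}}\big]+o(1)
=\alpha+\alpha\,\mathrm{Im}\big(c\,s^{i/2}\big)+o(1),
\]
where $c=\EE[B_1^{2+i}\bone_{\{B_1>0\}}]=2^{i/2}\,\Gamma\big(\frac{3+i}2\big)/\sqrt\pi\ne0$. Thus $\dot\Lambda_s$ has no limit as $s\downarrow0$.
\end{remark}

\section{Proof of Theorem \ref{thm:uniq}}\label{se:5}

In this section, $X_{0-}>0$ is arbitrary, and the only earlier result that we use is Lemma \ref{lem:G}. We first recall the minimal solution of \cite[Proposition 2.3]{CRS}, constructed by Tarski's argument as in \cite[Theorem 4.1]{LS2}.

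\begin{lemma}\label{lem:min}
There is a solution $(\underline X,\uL)$ of \eqref{prob} such that $\uL\le\Lambda$ for every solution $(X,\Lambda)$.
\end{lemma}

\begin{proof}
On the set of non-decreasing right-continuous functions $\ell:[0,\infty)\to[0,\alpha]$, consider the order-preserving map $(\mathcal T\ell)_t:=\alpha\PP(\inf\{s\ge0:\,Y_s\le\ell_s\}\le t)$. Its fixed points are the solutions. The set $\mathcal S:=\{\ell:\,\mathcal T\ell\le\ell\}$ contains all of them, as well as the constant $\alpha$. Its pointwise infimum $\uL$ is non-decreasing and upper semicontinuous, hence right-continuous. We have $\mathcal T\uL\le\mathcal T\ell\le\ell$ for all $\ell\in\mathcal S$, so $\mathcal T\uL\le\uL$. This implies $\mathcal T\uL\in\mathcal S$, and therefore $\mathcal T\uL=\uL$.
\end{proof}

Let $(X,\Lambda)$ be any solution, and let $\ut$ and $\uG$ be the counterparts of $\tau$ and $G$ for $\uL$. Since $\tau\le\ut$, Lemma \ref{lem:G}(c) gives
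\begin{equation}\label{comp}
G(t,x)-\uG(t,x)=\alpha\PP(Y_t>x,\ \tau<t\le\ut)\ge0,\quad x\ge\Lambda_{t-}.
\end{equation}
The heart of the proof is the following comparison on the other side of the free boundary.

\begin{lemma}\label{lem:key}
For every $t\ge0$,
\[
\int_0^{\Lambda_t}\uG(t,x)^+\dd x\le\int_0^{\Lambda_t}G(t,x)^+\dd x.
\]
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$ and a smooth convex function $\varphi$ with $(z-2\varepsilon)^+\le\varphi(z)\le(z-\varepsilon)^+$. Necessarily, $0\le\varphi'\le1$. Put
\[
N(s):=\int_0^{\Lambda_s}\varphi\big(\uG(s,x)\big)\dd x,\quad s\ge0,\qquad N(0-):=0.
\]

\textit{First Step.} By Lemma \ref{lem:G}(a), $N$ is right-continuous with left limits, and its jumps come only from the upper limit of integration. By \eqref{comp} and Lemma \ref{lem:G}(b), for $s\in[0,t]$,
\begin{equation}\label{jumps}
N(s)-N(s-)=\int_{\Lambda_{s-}}^{\Lambda_s}\varphi\big(\uG(s,x)\big)\dd x\le\int_{\Lambda_{s-}}^{\Lambda_s}G(s,x)^+\dd x=\int_{\Lambda_{s-}}^{\Lambda_s}G(t,x)^+\dd x.
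\end{equation}

\textit{Second Step.} Let $s>0$ be such that $\Lambda_s-\Lambda_{s-}<\varepsilon$ and $\uL_s-\uL_{s-}<\varepsilon$. We claim that $N$ is non-increasing in a neighborhood of $s$.

We have $\uG(s,\uL_s)=0$ and, by \eqref{comp}, $\uG(s,\Lambda_s)\le G(s,\Lambda_s)=0$. Since $x\mapsto\uG(s,x)+x$ is non-decreasing, $\uG(s,\cdot)<\varepsilon$ on both $[\uL_{s-},\uL_s]$ and $[\Lambda_{s-},\Lambda_s]$. By upper semicontinuity, there are $\eta>0$ and an open interval $I\subset(0,\infty)$ containing $s$ such that
\[
\uG<\varepsilon\quad\text{on}\quad I\times[\uL_{s-}-\eta,\uL_s+\eta]\quad\text{and on}\quad I\times[\Lambda_{s-}-\eta,\Lambda_s+\eta].
\]
On these two rectangles, $\varphi(\uG)=\varphi'(\uG)=0$. We shrink $I$ so that the graphs of $\uL$ and $\Lambda$ over $I$ lie in the interior of the first and the second rectangle, respectively. Then
\[
N(r)=\int_0^{\Lambda_s}\varphi\big(\uG(r,x)\big)\dd x,\quad r\in I.
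\]
For $x\le a:=\uL_s+\eta$, the integrand does not depend on $r\in I$: it vanishes in the first rectangle, and Lemma \ref{lem:G}(b) applies to the left of it. This proves the claim if $a\ge\Lambda_s$. If $a<\Lambda_s$, we use Lemma \ref{lem:G}(d) and integrate by parts. The boundary terms vanish, and on $I$ we get
\[
N'=\frac12\int_a^{\Lambda_s}\varphi'(\uG)\,\partial_{xx}\uG\dd x=-\frac12\int_a^{\Lambda_s}\varphi''(\uG)\,(\partial_x\uG)^2\dd x\le0.
\]

\textit{Third Step.} The second step applies to all but finitely many $s\in[0,t]$. So $N(t)$ is at most the sum of the jumps of $N$ at these finitely many times. The intervals $(\Lambda_{s-},\Lambda_s)$ are disjoint, and \eqref{jumps} yields $N(t)\le\int_0^{\Lambda_t}G(t,x)^+\dd x$. We conclude by letting $\varepsilon\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:uniq}]
Let $(X,\Lambda)$ be physical. We show that $\Lambda=\uL$. By Fubini's theorem and optional stopping,
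\[
\int_0^\infty\big(G(t,x)-\uG(t,x)\big)\dd x=\alpha\EE[Y_{t\wedge\ut}-Y_{t\wedge\tau}]=\alpha\EE[B_{t\wedge\ut}-B_{t\wedge\tau}]=0.
\]
Since $G(t,\cdot)\ge0$ on $[0,\Lambda_t]$ by Lemma \ref{lem:G}(e), Lemma \ref{lem:key} shows that the part of this integral over $[0,\Lambda_t]$ is non-negative. The part over $(\Lambda_t,\infty)$ is therefore non-positive. In view of \eqref{comp}, this forces
\begin{equation}\label{null}
\PP(Y_t>\Lambda_t,\ \tau<t\le\ut)=0,\quad t\ge0.
\end{equation}

Suppose that $\uL_s<\Lambda_s$ for some $s\ge0$. Then the event $\{\tau\le s<\ut\}$ has the positive probability $(\Lambda_s-\uL_s)/\alpha$, and $Y_s>\uL_s$ on it. Recall that $\uL$ is right-continuous and bounded by $\alpha$. So a Brownian motion started at time $s$ from any point above $\uL_s$ has a positive probability of staying above $\uL$ on $[s,s+1]$ and ending above $\alpha$. By the Markov property, this contradicts \eqref{null} with $t=s+1$.
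\end{proof}

\end{document}
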